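\documentclass[leqno,10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[a4paper,margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dx}{\,dx}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Solvability thresholds for double phase equations]{Solvability thresholds for double phase equations\\ with measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponents for which a double phase equation, with $1<p<n$, has a solution obtained by approximation for every measure datum. For $C^{0,\alpha}$ coefficients the exact range is $\frac{q-1}{p-1}<\frac n{n-p}\bigl(1+\frac\alpha{n-1}\bigr)$; outside it, even a fundamental solution may fail to exist. For $C^\infty$ coefficients we find the range up to its boundary. In particular, no bound on $q$ is needed if and only if $n-2\le(3+2\sqrt2)(p-1)$, that is, $n\le7$ when $p=2$. The same method gives the range in which minimizers with smooth coefficients are locally bounded. We also show that uniqueness can fail as soon as $\frac{q-1}{p-1}>1+\frac\alpha{n-1}$.
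\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the solvability of the Dirichlet problem
\begin{equation}\label{eq}
-\dv A(x,Du)=\mu\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega.
\end{equation}
Here $\Omega\subset\R^n$ is bounded and open, $n\ge2$, and $\mu$ is a finite signed measure. The model vector field is
\begin{equation}\label{model}
A(x,z)=|z|^{p-2}z+a(x)|z|^{q-2}z,\qquad 1<p<n,\quad p\le q<\infty,
\end{equation}
with a bounded coefficient $a\colon\R^n\to[0,\infty)$. These bounds on $p$ and $q$ are in force throughout. We write
\[
H(x,z):=|z|^p+a(x)|z|^q,\qquad h(x,z):=|z|^{p-1}+a(x)|z|^{q-1},
\]
and we allow any Carath\'eodory field such that, for some $0<\nu\le L$ and all $z$ and $z_1\ne z_2$,
\begin{equation}\label{A}
\langle A(x,z),z\rangle\ge\nu H(x,z),\qquad |A(x,z)|\le Lh(x,z),\qquad \langle A(x,z_1)-A(x,z_2),z_1-z_2\rangle>0.
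\end{equation}
Approximate solutions to \eqref{eq} always have a subsequence that converges almost everywhere, together with the gradients. The difficulty is whether the \emph{flux} $A(\cdot,Du)$ of the limit is integrable and solves the equation. We find when this is so, for H\"older and for smooth coefficients.

\subsection{Exponents and balance conditions}

Let $a\in C^{0,\alpha}$. Minimizers of the double phase functional are regular when $q/p\le1+\alpha/n$ \cite{CM,BCM}. For measure data and $p>2-1/n$, Song and Youn \cite{SY} and Song, Youn and Zatorska-Goldstein \cite{SYZ} proved existence and Calder\'on--Zygmund estimates under the balance condition
\begin{equation}\label{balance}
\frac{q-1}{p-1}<1+\frac\alpha{n-1}.
\end{equation}
Baroni \cite{Ba} proved pointwise potential estimates under the same condition. He also obtained existence for merely bounded $a$ when
\begin{equation}\label{old}
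\frac{q-1}{p-1}<\frac n{n-p};
\end{equation}
see \cite{Ch} for earlier existence results under generalized Orlicz growth. To our knowledge, the optimal range for existence was not known in any class of coefficients.

Our results for H\"older coefficients are governed by the exponents
\begin{equation}\label{exponents}
\bar q:=1+\frac{(n-1)(q-1)}{n-1+\alpha},\qquad s:=n'\min\Bigl\{1,\frac{\bar q'}{p'}\Bigr\},\qquad m:=\frac{n(p-1)}{n-p},
\end{equation}
where a prime denotes the H\"older conjugate. Condition \eqref{balance} says that $\bar q<p$. Since $m/(m+1)=n'/p'$, we have $s>1$ if and only if $\bar q-1<m$, that is,
\begin{equation}\label{threshold}
\frac{q-1}{p-1}<\frac n{n-p}\Bigl(1+\frac\alpha{n-1}\Bigr).
\end{equation}
The right-hand side is the product of those in \eqref{balance} and \eqref{old}.

\subsection{Solutions}

Let $W^{1,H}_0(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in the Musielak--Orlicz--Sobolev space generated by $H$. For a datum in $L^\infty(\Omega)$, the Browder--Minty theorem gives a unique \emph{energy solution} to \eqref{eq} in this space. Set $T_k(\tau):=\max\{-k,\min\{\tau,k\}\}$. If all the truncations $T_ku$ are Sobolev functions, we define $Du$ by $Du=DT_ku$ on $\{|u|<k\}$, as in \cite{B6}.

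\begin{definition}[SOLA]\label{def:sola}
A sequence $f_i\in L^\infty(\Omega)$ \emph{approximates} $\mu$ if $f_i\to\mu$ in $\mathcal D'(\Omega)$ and $\|f_i\|_{L^1}\to|\mu|(\Omega)$. A measurable function $u\colon\Omega\to\R$ is a \emph{SOLA} to \eqref{eq} if it is the almost everywhere limit of the energy solutions for such a sequence, $h(\cdot,Du)\in L^1_{\rm loc}(\Omega)$, and
\begin{equation}\label{weak}
\int_\Omega\langle A(x,Du),D\varphi\rangle\dx=\int_\Omega\varphi\,d\mu\qquad\text{for all }\varphi\in C_c^\infty(\Omega).
\end{equation}
\end{definition}

The truncations of such a limit belong to $W^{1,p}_0(\Omega)$ by Lemma~\ref{lem:compact}, so $Du$ is well defined. The mollifications of $\mu$ approximate $\mu$.

\subsection{H\"older coefficients}

We assume that, for some $\alpha>0$ and $\Lambda\ge1$,
\begin{equation}\label{Z}
a(x)\le\Lambda\bigl(a(y)+|x-y|^\alpha\bigr)\qquad\text{for all }x,y\in\R^n.
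\end{equation}
This condition comes from \cite{BCDM}. For $\alpha\le1$ it holds whenever $a\in C^{0,\alpha}$.

\begin{theorem}[Existence]\label{thm:holder}
Assume \eqref{A}, \eqref{threshold} and \eqref{Z}. Then \eqref{eq} has a SOLA for every finite signed measure $\mu$. Every SOLA satisfies $h(\cdot,Du)\in L^t(\Omega)$ for $1\le t<\min\{s,q'\}$.
\end{theorem}

\begin{theorem}[Sharpness]\label{thm:sharp}
Let $\alpha>0$ and $\bar q>p$. There is a bounded open set $G$ such that, for $a=\dist(\cdot,\R^n\setminus G)^\alpha$, every $A$ satisfying \eqref{A}, every $\Omega\ni0$ and $\mu=\delta_0$, the following holds.
\begin{itemize}
\item If \eqref{threshold} fails, then \eqref{eq} has no SOLA.
\item If \eqref{threshold} holds, then $h(\cdot,Du)\notin L^s(\Omega)$ for every SOLA $u$.
\end{itemize}
\end{theorem}

This coefficient satisfies \eqref{Z}, and belongs to $C^{0,\alpha}$ when $\alpha\le1$. Moreover $\bar q>p$ whenever \eqref{threshold} fails. Hence \eqref{threshold} is the exact range of solvability, and equality is not allowed. The exponent in Theorem~\ref{thm:holder} is sharp whenever $\bar q>p$ and $s\le q'$; the latter is automatic if $q\le n$.

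De Filippis, Kuusi and Mingione \cite{DKM} recently proved that SOLA are unique for strongly monotone, asymptotically homogeneous fields with $p$-growth, $p>2$. For double phase fields uniqueness can fail as soon as $\bar q>p$. We write $x=(x',x_n)$.

\begin{theorem}[Non-uniqueness]\label{thm:nonunique}
Let $p<\bar q<n$ and $\Omega=B_1$. In $B_1$, let either $a=(|x_n|-|x'|)_+^\alpha$ with $\alpha>0$, or $a=|x_n|^\alpha$ with $\alpha>q-1$. Then \eqref{eq}, with the model field and $\mu=\delta_0$, has a continuum of non-negative SOLA.
\end{theorem}

The first coefficient has the geometry of Zhikov's example \cite{Zh,ELM}. By increasing its exponent if necessary, we obtain a $C^{0,\alpha}$ example whenever $\alpha\le1$ and $\bar q>p$. This includes exponents with $q/p<1+\alpha/n$, for which minimizers are regular. The second coefficient gives polynomial examples, such as $-\Delta u-\dv(x_3^6|Du|^4Du)=\delta_0$ in dimension three.

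\subsection{Smooth coefficients}

A smooth non-negative function need not satisfy \eqref{Z} for any $\alpha>2$. Nevertheless, Borowski \cite{Bo} proved that smooth coefficients exclude the Lavrentiev phenomenon for all $p$ and $q$. One might expect them to remove every restriction on the exponents in \eqref{eq} as well. This turns out to depend on the dimension. For $\beta\ge1$ set
\begin{equation}\label{W}
\cW(\beta):=\min_{\substack{j\text{ even}\\ j>q-1}}\Bigl\{n-1+2j+\frac{\beta q(p-1)}{j+1-q}\Bigr\}-\beta(n-1-p).
\end{equation}

\begin{theorem}[Existence for smooth coefficients]\label{thm:smooth}
Let $\beta=(q-1)/(p-1)$.
\begin{itemize}
\item[(i)] Assume $\cW(\beta)>0$, $a\in C^\infty(\R^n)$ and \eqref{A}. Then \eqref{eq} has a SOLA for every finite signed measure. Every SOLA satisfies $h(\cdot,Du)\in L^t(\Omega)$ for some $t=t(n,p,q)>1$.
\item[(ii)] Assume $\cW(\beta)<0$. Then there are non-negative functions $a\in C_c^\infty(\Omega)$ and $f\in L^1(\Omega)$ such that \eqref{eq}, with the model field and $\mu=f$, has no SOLA.
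\end{itemize}
In particular, \eqref{eq} is solvable for all $q$, all smooth $a$ and all $\mu$ if and only if
\[
n-2\le(3+2\sqrt2)(p-1).
\]
\end{theorem}

The same function, evaluated at $q/p$, governs local boundedness when $\mu=0$. Without any regularity of $a$, minimizers are locally bounded if $1/p-1/q\le1/(n-1)$, by a theorem of Hirsch and Sch\"affner \cite{HS}.

\begin{theorem}[Boundedness for smooth coefficients]\label{thm:bounded}
If $\cW(q/p)>0$ and $a\in C^\infty(\R^n)$, then every local minimizer of $\int H(x,Du)\dx$ is locally bounded. If $\cW(q/p)<0$, this fails for some smooth $a\ge0$. In particular, local boundedness holds for all $q$ and all smooth $a$ if and only if
\[
n-1\le3p+2\sqrt{2p(p-1)}.
\]
\end{theorem}

For $p=2$ the two dimension bounds are $n\le7$ and $n\le11$. To derive them, minimize in \eqref{W} over real $j>q-1$. This gives
\[
\cW_0(\beta)=n-1+2(q-1)+2\sqrt{2\beta q(p-1)}-\beta(n-1-p),
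\]
and rounding $j$ up to an even integer shows that $\cW_0\le\cW\le\cW_0+4$. The last assertions of the two theorems then follow from the preceding ones and the identities
\begin{align*}
\frac1{q-1}\cW_0\Bigl(\frac{q-1}{p-1}\Bigr)&=\frac{n-1}{q-1}+3+2\sqrt{2q'}-\frac{n-2}{p-1},\\
\frac pq\,\cW_0\Bigl(\frac qp\Bigr)&=\frac{p(n-3)}q+3p+2\sqrt{2p(p-1)}-(n-1).
\end{align*}
We do not treat the borderline case $\cW=0$, nor uniqueness when $\bar q\le p$.

\subsection{Outline of the proofs}

The a priori estimates use the equation only through the classical truncation bound \cite{BG,B6}: the energy between two levels of $u$ is at most a constant times their distance. On a cube of side $w$ where $a$ is essentially constant, this bound alone shows that the integral of the flux is $O(w)$. Theorem~\ref{thm:holder} follows by adapting $w$ to the level of $u$ and counting the cubes on which $u$ is mostly large. For Theorem~\ref{thm:sharp}, we let the set $\{a>0\}$ guide the flux through a sequence of labyrinths of infinite total length.

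A smooth coefficient is close to a polynomial, so it cannot form a fine labyrinth. It can, however, form a thin tube with an insulating wall, as $a=(|x'|^2-\delta^2)^j$ does. These tubes give our counterexamples, and Section~\ref{sec:wall} shows that nothing worse can happen. A line through an insulated region must cross a wall on both sides, and we count the roots of the Taylor polynomial of $a$ at the two crossings. The result is a Poincar\'e inequality on hypersurfaces. The idea of working on well-chosen hypersurfaces comes from \cite{BS,HS}. To exclude winding of the flux at small scales, we use Kurdyka's decomposition of semialgebraic sets.

\section{Preliminaries}

\subsection{Notation}

We denote by $c\ge1$ a constant that may change from line to line. Unless otherwise stated, it may depend on the fixed exponents, on $\Omega,\nu,L$, on the constant $M$ below, and on $\Lambda$ and finitely many norms of $a$. We write $X\lesssim Y$ for $X\le cY$, and $X\approx Y$ if also $Y\lesssim X$. To treat both parts of the flux at once, we let $(\gamma,b)$ stand for either $(p,1)$ or $(q,a)$.

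\subsection{Truncation estimates and compactness}

For an open set $U$ and $M>0$, let $\cS(U,M)$ be the class of measurable $u\colon U\to\R$ whose truncations belong to $W^{1,p}_{\rm loc}(U)$ and which satisfy
\begin{equation}\label{slab}
\int_{U\cap\{k_1<u<k_2\}}H(x,Du)\dx\le M(k_2-k_1)\qquad\text{for all }k_1<k_2.
\end{equation}
Let $u\in\cS(U,M)$ and $X\subset U\cap\{|u-k_0|\le k\}$. For any measurable $\phi\ge0$ and $1\le t\le\gamma'$, H\"older's inequality gives
\begin{align}
\int_Xb|Du|^{\gamma-1}\phi\dx&\le(2Mk)^{1/\gamma'}\Bigl(\int_Xb\,\phi^\gamma\dx\Bigr)^{1/\gamma},\label{H1}\\
\int_X\bigl(b|Du|^{\gamma-1}\bigr)^t\dx&\le(2Mk)^{t/\gamma'}\|b\|_{L^\infty(X)}^{t/\gamma}|X|^{1-t/\gamma'}.\label{Ht}
\end{align}
Let $\cS_0(M)$ consist of the functions in $\cS(\R^n,M)$ that vanish outside $\Omega$. For these, Sobolev's inequality applied to $T_ku$ gives
\begin{equation}\label{level}
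|\{|u|>k\}|\le ck^{-m}\qquad\text{for all }k>0.
\end{equation}

\begin{lemma}\label{lem:compact}
Let $u_i$ be the energy solutions for data $f_i\in L^\infty(\Omega)$ with $\|f_i\|_{L^1}\le\nu M$, extended by zero. Then $u_i\in\cS_0(M)$. Along a subsequence, $u_i\to u$ and $Du_i\to Du$ almost everywhere, where $u\in\cS_0(M)$ and $T_ku\in W^{1,p}_0(\Omega)$ for all $k$. If $f_i$ approximates $\mu$ and $h(\cdot,Du_i)$ is equi-integrable, then $u$ is a SOLA.
\end{lemma}

\begin{proof}
This is the argument of \cite{BG,B6}. Let $T$ be the truncation between $k_1$ and $k_2$. Testing with $T(u_i)-T(0)$ gives \eqref{slab}. By Rellich's theorem and \eqref{level}, a subsequence converges almost everywhere to a finite limit $u$, and \eqref{slab} passes to the limit by lower semicontinuity. The gradients are bounded in measure, since $|\{|Du_i|>\lambda\}|\le ck^{-m}+2Mk\lambda^{-p}$ for all $k$. Testing the difference of two equations with $T_\eps(u_i-u_l)$ gives
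\[
\int_{\{|u_i-u_l|<\eps\}}\langle A(x,Du_i)-A(x,Du_l),Du_i-Du_l\rangle\dx\le2\nu M\eps.
\]
By strict monotonicity, $Du_i$ is therefore Cauchy in measure. Its limit is $Du$, because the truncations converge weakly. The last assertion follows from Vitali's theorem.
\end{proof}

In particular, every SOLA belongs to $\cS_0(M)$ for each $M>|\mu|(\Omega)/\nu$.

\section{Flux estimates on cells}

A \emph{$w$-cell} is the image $C$ of $(0,1)^n$ under a $C^1$ diffeomorphism $\phi$ such that
\[
|D\phi|\le c_0w,\qquad \sup|\det D\phi|\le c_0\inf|\det D\phi|.
\]
The constant $c_0$ will always be under control. A cube of side $w$ is a $w$-cell, but cells may be arbitrarily thin. Suppose that a bounded function $v\in W^{1,\gamma}(C)$ vanishes on half of $C$. Applying the Sobolev--Poincar\'e inequality to $v\circ\phi$, we get
\begin{equation}\label{sob}
\Bigl(\frac1{|C|}\int_C|v|^{\gamma\chi}\dx\Bigr)^{1/\chi}\le\frac{cw^\gamma}{|C|}\int_C|Dv|^\gamma\dx\qquad\text{if }1\le\chi<\infty,\quad\chi(n-\gamma)\le n.
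\end{equation}

\begin{lemma}\label{lem:cell}
Let $u\in\cS(U,M)$, let $C\subset U$ be a $w$-cell on which $0<b_0\le b\le c_0b_0$, and let $1\le t<\min\{n',\gamma'\}$. Then
\begin{equation}\label{cell.all}
\int_C\bigl(b|Du|^{\gamma-1}\bigr)^t\dx\le c|C|^{1-t}(wM)^t.
\end{equation}
Moreover, let $v$ be one of the functions $|u|$, $(u-k_0)_\pm$, and let $k>0$ and $e\ge0$ satisfy
\[
|C\cap\{v>k/2\}|\le\frac{|C|}2,\qquad \int_{C\cap\{k/2<v\le2k\}}b|Du|^\gamma\dx\le ke.
\]
Then
\begin{equation}\label{cell.low}
b_0|C\cap\{v>k\}|\le cw^\gamma k^{1-\gamma}e,\qquad \int_{C\cap\{k<v\le2k\}}\bigl(b|Du|^{\gamma-1}\bigr)^t\dx\le c|C|^{1-t}(we)^t.
\end{equation}
The constant $c$ depends only on $n,\gamma,t$ and $c_0$.
\end{lemma}

\begin{proof}
We may assume $e>0$. Put $\theta=|C\cap\{v>k\}|/|C|$ and $\xi=w^\gamma k^{1-\gamma}e/(b_0|C|)$. Inequality \eqref{sob} for $\min\{(v-k/2)_+,k/2\}$ gives $\theta\le c\xi^\chi$, and this trivially holds for $\chi=0$ too. The case $\chi=1$ is the first inequality in \eqref{cell.low}. By H\"older's inequality,
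\begin{equation}\label{cell.aux}
\frac1{|C|}\int_{C\cap\{k<v\le2k\}}\bigl(b|Du|^{\gamma-1}\bigr)^t\dx\le c\Bigl(\frac{ke}{|C|}\Bigr)^{t/\gamma'}b_0^{t/\gamma}\theta^{1-t/\gamma'}\le c\Bigl(\frac{we}{|C|}\Bigr)^t\xi^{\chi(1-t/\gamma')-t/\gamma}.
\end{equation}
The last exponent vanishes for $\chi_t=t/(\gamma-t(\gamma-1))\ge1$, and $\chi_t(n-\gamma)<n$ because $t<n'$. This proves \eqref{cell.low}.

For \eqref{cell.all}, let $k_0$ be a median of $u$ on $C$. Take $v=(u-k_0)_\pm$, $e=2M$ and $k=2^l$ with $l\in\Z$. The corresponding values of $\xi$ form a geometric sequence. Use \eqref{cell.aux} with $\chi=0$ if $\xi>1$, and with a fixed admissible $\chi>\chi_t$ if $\xi\le1$. Summing over $l$ gives the claim, since $Du=0$ almost everywhere on $\{u=k_0\}$.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $u\in\cS(U,M)$. Let $R\subset U$ be an open convex set of diameter at most $c_0w$ on which $a\ge b_0>0$. Then the medians of $u$ on any two cubes of side $w$ contained in $R$ differ by at most $cw\,(b_0w^{n-1})^{-1/(q-1)}$.
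\end{lemma}

\begin{proof}
Let $\tau$ be the difference, and let $v$ be the truncation of $u$ between the two medians. Then $v$ attains each of its extreme values on a fixed fraction of $R$. Poincar\'e's inequality and \eqref{slab} give $\tau^qw^n\le cw^q\int_R|Dv|^q\dx\le cw^qM\tau/b_0$.
\end{proof}

\section{A Poincar\'e inequality for smooth coefficients}\label{sec:wall}

In this section we work in $\R^N$ with $N=n-1$. We fix $\beta\ge1$ with $\cW(\beta)>0$, and a function $a\ge0$ on $\R^N$ that is bounded together with all its derivatives. We set $\eta=2^{-N-2}$. Radii are at most a fixed number $\bar\delta$, on which the constants may depend.

\begin{lemma}\label{lem:wall}
There is $\sigma=\sigma(n,p,q,\beta)\in(0,1/2)$ with the following property. Let $B=B_\delta(x_0)$, and let $v\in W^{1,p}(2B)$ satisfy
\[
|B\cap\{v\ge1\}|\ge\eta|B|,\qquad |2B\cap\{v>0\}|\le\eta|2B|.
\]
Then
\[
\int_{2B}a\dx\le c\delta^\sigma\bigl(\cQ+\cP^\beta\bigr),\qquad\text{where}\quad \cP=\int_{2B}|Dv|^p\dx,\quad \cQ=\int_{2B}a|Dv|^q\dx.
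\]
\end{lemma}

\begin{proof}
\emph{Step 1: choice of the constants.} Put $\ell_*=q(p-1)/(2N)$ and $\ell_j=\max\{j+1-q,\ell_*\}$. We fix $\sigma\in(0,1/2)$ such that
\begin{equation}\label{sigma}
N+(1-\sigma)\Bigl[2j+\frac{\beta q(p-1)}{\ell_j}\Bigr]\ge\beta(N-p)+\sigma\qquad\text{for every even }j\ge0.
\end{equation}
This is possible. If $\ell_j=\ell_*$, the left-hand side is at least $N+\beta N$. Otherwise it is at least $1-\sigma$ times the minimum in \eqref{W}, and we use $\cW(\beta)>0$. Next we fix an integer $d$ with
\[
\sigma(d+1)\ge\beta N+2+q(1+q/\ell_*).
\]
Let $\lambda=\sup_{2B}a$. It suffices to bound $\lambda\delta^N$. Poincar\'e's inequality gives $\cP\gtrsim\delta^{N-p}$, which proves the claim if $\delta$ is bounded away from zero or if $\lambda\le\delta^{\beta N+1}$. We therefore assume that $\delta$ is small and $\lambda>\delta^{\beta N+1}$. Adding a constant to the Taylor polynomial of $a$ at $x_0$, we obtain a polynomial $P$ of degree at most $d$ with
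\begin{equation}\label{taylor}
a\le P\le a+c\delta^{\sigma(d+1)}\qquad\text{in }B_{2\delta^\sigma}(x_0).
\end{equation}

\emph{Step 2: choice of a segment.} By the Remez inequality \cite{BrG}, the supremum of $|P|$ on $2B$ is controlled by its supremum on any subset of measure at least $\eta|B|/2$. Hence, for large $c$, the set $F=B\cap\{v\ge1\}\cap\{P\ge\lambda/c\}$ has measure at least $\eta|B|/2$. For each $x\in F$, the vectors $z\in B_\delta(0)$ with $v(x+z)\le0$ and $v(x-z)\le0$ form a set of measure at least $|B|-2\eta|2B|=|B|/2$. For any $\Phi\ge0$ we also have
\[
\int_B\int_{B_\delta(0)}\int_{-1}^1\Phi(x+\tau z)\,d\tau\,dz\dx\le2|B|\int_{2B}\Phi\dx.
\]
By Chebyshev's inequality we can thus choose $x\in F$ and $|z|<\delta$ such that $g(\tau)=|\langle Dv(x+\tau z),z\rangle|$ satisfies
\begin{equation}\label{segment}
\int_{-1}^0g\ge1,\qquad\int_0^1g\ge1,\qquad \int_{-1}^1g^p\le c\delta^{p-N}\cP,\qquad \int_{-1}^1a(x+\tau z)g^q\le c\delta^{q-N}\cQ.
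\end{equation}

\emph{Step 3: counting roots.} Write $R(\tau)=P(x+\tau z)=R(0)\prod_i(1-\tau/\zeta_i)$ with $\zeta_i\in\mathbb C$. We have $R(0)\ge\lambda/c$. By \eqref{taylor}, $0\le R\le c$ on $[-T,T]$, where $T=\delta^{\sigma-1}\ge2$. Let $j_\pm$ be the number of roots with $|\zeta_i|<2$ and $\pm\operatorname{Re}\zeta_i>0$. Both numbers are even: non-real roots come in conjugate pairs, and real roots in $(-2,2)$ have even multiplicity. Replacing $z$ by $-z$ if necessary, assume $j:=j_+\le j_-$.

Choose $\tau_0\in[0,T]$ at distance at least $T/(4d)$ from all the roots. Then $|1-\tau_0/\zeta_i|\ge1/c$ for all $i$, and $|1-\tau_0/\zeta_i|\ge T/c$ if $|\zeta_i|<2$. Since $R(\tau_0)\le c$, we obtain
\begin{equation}\label{twowalls}
\lambda\le cT^{-2j}=c\delta^{2j(1-\sigma)}.
\end{equation}
For $\tau\in[0,1]$, each root not counted by $j_+$ satisfies $|1-\tau/\zeta_i|\ge1/2$. Let $\varrho(\tau)$ be the minimum of $1$ and the distances from $\tau$ to the real parts of the $j$ roots that are counted. Then
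\begin{equation}\label{lowerR}
R(\tau)\ge\lambda\varrho(\tau)^j/c\qquad\text{for }\tau\in[0,1].
\end{equation}

\emph{Step 4: crossing the wall.} Let $y=\delta^{q(1-\sigma)/\ell_j}$ and $I=[0,1]\cap\{\varrho<y\}$, so that $|I|\le2dy$. Since $j/\ell_j\le1+q/\ell_*$, the choice of $d$ gives $\lambda y^j\ge\delta^{\sigma(d+1)-1}$. As $\delta$ is small, \eqref{taylor} and \eqref{lowerR} imply that $a(x+\tau z)\ge\lambda\varrho^j/c\ge\lambda\varrho^{q-1+\ell_j}/c$ on $[0,1]\setminus I$. Therefore
\[
\Bigl(\int_{[0,1]\setminus I}a(x+\tau z)^{-1/(q-1)}\,d\tau\Bigr)^{q-1}\le\frac c{\lambda y^{\ell_j}}.
\]
We use H\"older's inequality with exponent $p$ on $I$ and with exponent $q$ on its complement. By \eqref{segment},
\[
1\le\int_0^1g\le c\bigl(y^{p-1}\delta^{p-N}\cP\bigr)^{1/p}+c\Bigl(\frac{\delta^{q\sigma}\cQ}{\lambda\delta^N}\Bigr)^{1/q}.
\]
If the second term is at least $1/2$, then $\lambda\delta^N\le c\delta^\sigma\cQ$. Otherwise $\cP\gtrsim\delta^{N-p}y^{1-p}$, and \eqref{twowalls} and \eqref{sigma} give
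\[
\lambda\delta^N\le c\delta^{N+2j(1-\sigma)}\le c\delta^\sigma\bigl(\delta^{N-p}y^{1-p}\bigr)^\beta\le c\delta^\sigma\cP^\beta.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:poincare}
Let $U\subset\R^N$ be open, and let $v\in W^{1,p}(U)$ satisfy $0\le v\le1$ and $|\{v>0\}|\le V$. Define $\delta_0$ by $\eta|B_{\delta_0}|=V$, assume $\delta_0\le\bar\delta$, and let $U'=\{x:B_{\delta_0}(x)\subset U\}$. Then, with $\eps=\sigma/N$,
\[
\int_{U'\cap\{v=1\}}a\dx\le cV^\eps\Bigl[\int_Ua|Dv|^q\dx+\Bigl(\int_U|Dv|^p\dx\Bigr)^\beta\Bigr].
\]
\end{proposition}

\begin{proof}
Let $x\in U'$ be a density point of $\{v=1\}$. Put $B^i=B_{2^{-i}\delta_0}(x)$ and
\[
\tau_i=\min\bigl\{\tau\ge0:|B^i\cap\{v>\tau\}|\le\eta|B^i|\bigr\}.
\]
Then $|B^i\cap\{v\ge\tau_i\}|\ge\eta|B^i|$. Moreover $\tau_0=0$, and $\tau_i=1$ for large $i$. Set $\kappa=\sigma/\max\{q,\beta p\}$. There is $i\ge1$ such that
\[
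\tau_i-\tau_{i-1}\ge(2^\kappa-1)2^{-i\kappa},
\]
because the right-hand sides add up to $1$. Apply Lemma~\ref{lem:wall} to $(v-\tau_{i-1})/(\tau_i-\tau_{i-1})$ with $B=B^i$. By the choice of $\kappa$,
\[
\int_{B^{i-1}}a\dx\le c\delta_0^\sigma\Bigl[\int_{B^{i-1}}a|Dv|^q\dx+\Bigl(\int_{B^{i-1}}|Dv|^p\dx\Bigr)^\beta\Bigr].
\]
By Besicovitch's theorem, a subfamily of these balls with bounded overlap covers almost all of $U'\cap\{v=1\}$. We sum over it and use $\beta\ge1$.
\end{proof}

\section{Proofs of the existence and boundedness results}

Let $u\in\cS_0(M)$ and write
\[
E_k=\{k<|u|\le2k\},\qquad \mathcal F=a|Du|^{q-1}.
\]
Estimate \eqref{cell.all} on a cube containing $\Omega$ bounds $|Du|^{p-1}$ in $L^t$ for $t<n'$. Estimate \eqref{Ht} bounds $\mathcal F$ in $L^{q'}(\{|u|\le2\})$. In view of Lemma~\ref{lem:compact}, Theorem~\ref{thm:holder} and Theorem~\ref{thm:smooth}(i) therefore follow once we show, for the relevant exponents $t>1$, that
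\begin{equation}\label{goal}
\int_{E_k}\mathcal F^t\dx\le ck^{-\kappa}\qquad\text{for some $\kappa>0$ and all $k\ge2$, $u\in\cS_0(M)$}.
\end{equation}
For fixed $k$, we call a cell $C$ \emph{low} if $|C\cap\{|u|>k/2\}|\le|C|/2$, and \emph{high} otherwise. We set
\[
e_C=\frac1k\int_{C\cap\{k/2<|u|\le2k\}}a|Du|^q\dx.
\]
By \eqref{slab}, $\sum e_C\le3M$ for every disjoint family of cells.

\subsection{Proof of Theorem~\ref{thm:holder}}

Let $1\le t<\min\{s,q'\}$ and $V=k^{-m}$. Divide $\R^n$ into cubes $Q$ of side $w\le1$. By \eqref{Z}, on each cube either $\sup a\le cw^\alpha$, or $0<\sup a\le c\inf a$.

We apply \eqref{Ht} and \eqref{level} on the union of the cubes of the first kind. Among the remaining cubes at most $cVw^{-n}$ are high, and on each of them we apply \eqref{cell.all}. On the low ones we apply \eqref{cell.low} and use $\sum e_Q^t\le(3M)^t$. The three contributions give
\begin{equation}\label{three}
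\int_{E_k}\mathcal F^t\dx\lesssim V\Bigl(\frac kV\,w^{\alpha/(q-1)}\Bigr)^{t/q'}+Vw^{-(n-1)t}+w^{n-(n-1)t}.
\end{equation}
Put $\vartheta=\min\{p',\bar q'\}$ and choose $w$ by $w^{-(n-1)\vartheta}=k/V=k^{m+1}$. Since $(n-1)\bar q'=(n-1)q'+\alpha/(q-1)$ and $\vartheta\le\bar q'$, the first term in \eqref{three} is at most the second. Since $\vartheta\le p'$, we have $w^n\le V$, so the third term is at most the second as well. Finally, $s=\vartheta m/(m+1)$, and hence
\[
\int_{E_k}\mathcal F^t\dx\lesssim Vw^{-(n-1)t}=k^{-m(1-t/s)}.
\]
This is \eqref{goal}.\qed

\subsection{Proof of Theorem~\ref{thm:smooth}(i)}

We may assume that $a$ has compact support. By \eqref{Ht}, $\int_{E_k}\mathcal F^{q'}\dx\le ck$. By interpolation it is thus enough to prove \eqref{goal} for $t=1$, with $\kappa=\kappa(n,p,q)$. Call a set $X$, depending on $k$, \emph{negligible} if
\[
\int_Xa\dx\le ck^{1-q-\kappa'}\qquad\text{for some }\kappa'=\kappa'(n,p,q)>0.
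\]
By \eqref{H1}, such a set contributes at most $ck^{-\kappa'/q}$ to $\int_{E_k}\mathcal F\dx$.

\emph{Step 1: slicing.} Let $v=\min\{(8|u|/k-1)_+,1\}$. By \eqref{slab} and \eqref{level},
\[
\int|Dv|^p\dx\le ck^{1-p},\qquad\int a|Dv|^q\dx\le ck^{1-q},\qquad|\{v>0\}|\le ck^{-m}.
\]
Let $\eps$ be as in Proposition~\ref{prop:poincare}, and fix $\tau>0$ with $\eps(m-\tau)-\beta\tau\ge\tau$. For each $i\in\{1,\dots,n\}$ there is a set $Z_i\subset\R$, with $|Z_i|\le3k^{-\tau}$, such that on the hyperplanes $\{x_i=\xi\}$ with $\xi\notin Z_i$ the three bounds above hold with an additional factor $k^\tau$. We apply Proposition~\ref{prop:poincare} on these hyperplanes and integrate in $\xi$ over a bounded interval. Since $\beta(p-1)=q-1$,
\begin{equation}\label{sliced}
\int_{\{|u|\ge k/4\}\cap\{x_i\notin Z_i\}}a\dx\le ck^{1-q-\tau}.
\end{equation}

\emph{Step 2: decomposition into cells.} Put $w=k^{-\tau/(2n)}$ and fix an integer $d\ge2nq/\tau$. Cover $\Omega$ by at most $ck^{\tau/2}$ non-overlapping cubes of side $w$. On each cube, the Taylor polynomial $P$ of $a$ of degree $d$ satisfies $|a-P|\le c_1k^{-q}$. The union of the sets $\{P\le2c_1k^{-q}\}$ is negligible. We split the rest of each cube according to the dyadic size of $P$. This gives at most $c\log k$ semialgebraic sets of bounded complexity, on each of which $a$ is comparable to a positive constant.

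Apply Lemma~\ref{lem:decomp} to these sets with $\theta=k^{-q}$. The uncovered part has measure at most $ck^{-q}\log k$ and is negligible. We are left with at most $ck^{\tau/2}(\log k)^{n+1}$ disjoint $w$-cells of bounded complexity. By \eqref{cell.low}, the low cells contribute at most $cw\sum e_C\le cw$ to $\int_{E_k}\mathcal F\dx$.

\emph{Step 3: high cells are essentially small.} If $C$ is high, then $(k/2-|u|)_+$ vanishes on half of $C$. By \eqref{sob} with $\chi=1$,
\[
\int_{C\cap\{|u|<k/4\}}a\dx\le cw^qk^{-q}\int_{C\cap\{|u|<k/2\}}a|Du|^q\dx.
\]
Summing, and using \eqref{slab} and \eqref{sliced}, we find
\begin{equation}\label{high}
\sum_{C\text{ high}}\int_{C\cap\{x_i\notin Z_i\}}a\dx\le ck^{1-q}\bigl(w^q+k^{-\tau}\bigr).
\end{equation}
Since $a$ is comparable to a constant on $C$, Lemma~\ref{lem:marginal} allows us to replace $Z_i$ in \eqref{high} by a set $Z_i(C)$ made of at most $c$ intervals of length at most $3k^{-\tau}$. Thus, after removing a negligible set, each high cell $C$ is contained in $Z_1(C)\times\dots\times Z_n(C)$. This product is covered by at most $c$ cubes $Q'$ of side $k^{-\tau}$.

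Apply Lemma~\ref{lem:decomp} to each set $C\cap Q'$, again with $\theta=k^{-q}$. The uncovered parts have total measure at most $ck^{-q}$. Altogether we obtain at most $ck^{\tau/2}(\log k)^{2n+1}$ cells, now $k^{-\tau}$-cells. By \eqref{cell.all}, the integral of $\mathcal F$ over each of them is at most $ck^{-\tau}$. Their total contribution is at most $ck^{-\tau/2}(\log k)^{2n+1}$, and \eqref{goal} follows.\qed

\subsection{Proof of Theorem~\ref{thm:bounded} when $\cW(q/p)>0$}

Fix a ball $B_{R_0}$ compactly contained in the domain, with $R_0\le1$; constants may now depend on $R_0$. Let $S$ be a concentric sphere with radius in $[R_0/2,R_0]$. We claim that if $0\le v\in W^{1,p}(S)$ and the area $V$ of $\{v>0\}$ is small, then
\begin{equation}\label{sphere}
\int_S(v^p+av^q)\le cV^\eps\bigl(\mathcal E+\mathcal E^{q/p}\bigr),\qquad \mathcal E=\int_SH(x,Dv).
\end{equation}
For $v^p$ this is the usual Poincar\'e inequality for functions with small support. For $av^q$, apply Proposition~\ref{prop:poincare} with $\beta=q/p$, in two overlapping charts, to $\min\{(2^{-l}v-1)_+,1\}$. This gives
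\[
2^{lq}\int_{\{v\ge2^{l+1}\}}a\le cV^\eps\Bigl[\int_{\{2^l<v<2^{l+1}\}}a|Dv|^q+\Bigl(\int_{\{2^l<v<2^{l+1}\}}|Dv|^p\Bigr)^{q/p}\Bigr],
\]
and we sum over $l\in\Z$.

Let $u$ be a local minimizer, $v=(u-k)_+$ and $R_0/2\le r<R\le R_0$. Put
\[
Y(k,R)=|B_R\cap\{u>k\}|+\int_{B_R}H(x,Dv)\dx,
\]
and assume that $Y(k,R)/(R-r)$ is small. For radii in a set $I\subset(r,R)$ with $|I|\ge(R-r)/2$, we have $V+\mathcal E\le2Y(k,R)/(R-r)$. Let $\psi$ be the radial cut-off that equals $1$ on $B_r$ and has radial derivative $-\mathbf 1_I/|I|$. By \eqref{sphere}, $\psi^qv$ has finite energy, so it can be used to test the Euler--Lagrange equation. Young's inequality and \eqref{sphere} then give
\[
\int_{B_r}H(x,Dv)\dx\le c\int_{B_R}H(x,vD\psi)\dx\le\frac{c}{(R-r)^{C}}\,Y(k,R)^{1+\eps},
\]
with $C=C(n,p,q)\ge1$. For $k'>k$, Poincar\'e's inequality bounds $(k'-k)^p|B_r\cap\{u>k'\}|$ by a multiple of the left-hand side.

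Take $k_i=k_0+1-2^{-i}$, $R_i=(1+2^{-i})R_0/2$ and $Y_i=Y(k_i,R_i)$. We have shown that $Y_{i+1}\le c\,2^{(C+p)i}Y_i^{1+\eps}$ as long as $2^iY_i$ is small. If $k_0$ is large, then $Y_0$ is small, and induction gives $Y_i\le2^{-(C+p)i/\eps}Y_0$. Hence $u\le k_0+1$ in $B_{R_0/2}$. The same argument applies to $-u$.\qed

\section{The counterexamples}

\subsection{Labyrinths: proof of Theorem~\ref{thm:sharp}}

We prove a local statement that involves no boundary condition. Let $U$ be a neighborhood of $0$, and let $u\in\cS(U,M)$ have locally integrable flux and satisfy \eqref{weak} in $U$ with $\mu=\delta_0$. We show that $h(\cdot,Du)^{\max\{s,1\}}$ is not integrable near $0$. When $s\le1$ this is a contradiction.

\emph{Step 1: one labyrinth.} Fix an integer $J\ge2$ and $w\in(0,1)$, and put $r=Jw$ and $\ell=J^nw$. Consider the lattice box
\[
\mathcal B=\{0,\dots,J-1\}^{n-1}\times\{J+1,\dots,2J\}.
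\]
Traverse it by a nearest-neighbor path that visits each point once and exhausts the layers $\{z_n=J+1\},\dots,\{z_n=2J\}$ in turn. We use the usual back-and-forth path, which enters each layer at a corner. For $z\in\mathcal B$, let $\pi(z)\in\{0,\dots,J^n-1\}$ be the position of $z$ along the path. For $z\in\Z^n\setminus\mathcal B$, let
\[
\pi(z)=J^{n-1}\min\bigl\{(|z|_\infty-J-1)_+,J\bigr\}.
\]
Then $|\pi(z)-\pi(z')|\le2J^{n-1}$ whenever $|z-z'|_\infty\le1$.

Let $\Gamma$ be the graph with vertices $\{z\in\Z^n:J\le|z|_\infty\le2J+1\}$, in which nearest neighbors $z,z'$ are joined if $|\pi(z)-\pi(z')|\le1$. This graph is connected. Indeed, the part of each shell $\{|z|_\infty=i\}$ outside $\mathcal B$ is connected, and $\pi$ is constant on it. For $J<i\le2J$ it is joined to the corner where the path enters that shell. The two extreme shells are joined to the ends of the path.

Choose $0\le\theta\in C_c^\infty(-3/4,3/4)$ whose integer translates add up to $1$, and define
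\[
\zeta(x)=\sum_{z\in\Z^n}\Bigl(1-\frac{\pi(z)}{J^n}\Bigr)\prod_{i=1}^n\theta\Bigl(\frac{x_i}w-z_i\Bigr).
\]
Let $Q_z$ be the closed cube with center $wz$ and side $w$, and let $D=\bigcup_{z\in\Gamma}Q_z\subset\{r/2\le|x|_\infty\le3r\}$. Then $\zeta\in C_c^\infty(\R^n)$, $\zeta(0)=1$, and $D\zeta$ is supported in $D$. For an edge $e$ of $\Gamma$, viewed as a segment, let $R_e(\lambda)$ be the open $\lambda w$-neighborhood of $we$ in the maximum norm. On $R_e(1/4)$ only the two endpoints of $e$ contribute to $\zeta$. Hence
\begin{equation}\label{zeta}
|D\zeta|\le c/r\quad\text{everywhere},\qquad |D\zeta|\le c/\ell\quad\text{on }G_0:=\bigcup_eR_e(1/4)\subset D.
\end{equation}

\emph{Step 2: the flux follows the labyrinth.} Suppose that $a=\dist(\cdot,\R^n\setminus G_0)^\alpha$ in $D$ and that $(-4r,4r)^n\subset U$. Let $k_z$ be a median of $u$ on $\frac14Q_z$. We have $a\ge(w/8)^\alpha$ on $R_e(1/8)$. By Lemma~\ref{lem:chain}, $k_z$ changes by at most $cw^{1-(n-1)/(\bar q-1)}$ along each edge. As $\Gamma$ is connected and has at most $cJ^n$ vertices, there is $\bar k\in\R$ such that
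\[
|k_z-\bar k|\le k:=cK\quad\text{for all }z\in\Gamma,\qquad\text{where }K=\ell\,w^{-(n-1)/(\bar q-1)}.
\]
Put
\begin{equation}\label{omega}
\omega=K^{p-1}r^{n-p}=\bigl(J^pw^{(\bar q-p)/(\bar q-1)}\bigr)^{n-1}=\bigl(r^nw^{-(n-1)s}\bigr)^{p/n'}.
\end{equation}
The functions $\min\{(\pm(u-\bar k)-k)_+,k\}$ vanish on a fixed fraction of each $Q_z$. By Poincar\'e's inequality on these cubes and \eqref{slab}, the set $X=D\cap\{|u-\bar k|>2k\}$ satisfies
\[
|X|\le cw^pk^{1-p}\le cr^n(J^p\omega)^{-1}.
\]
Fix $t\in(1,n')$. We use \eqref{H1} on $D\setminus X$. On $X$ we use H\"older's inequality and \eqref{cell.all} for the cube $(-4r,4r)^n$. This gives
\[
\frac1r\int_D|Du|^{p-1}\dx\le c\,\omega^{1/p}+c(J^p\omega)^{-1/t'}.
\]
Testing \eqref{weak} with $\zeta$ and recalling \eqref{zeta}, we obtain
\begin{equation}\label{forced}
1\le\frac c\ell\int_Da|Du|^{q-1}\dx+c\,\omega^{1/p}+c(J^p\omega)^{-1/t'}.
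\end{equation}

\emph{Step 3: infinitely many labyrinths.} Let $\omega_i=i^{-p/n'}$. Since $\bar q>p$, for each $J$ the relation \eqref{omega} with $\omega=\omega_i$ determines $w$. Moreover $w\le J^{-p}$, so $r\to0$ as $J\to\infty$. We can therefore choose $J_i$ inductively such that $J_i^p\omega_i\ge i$ and $r_{i+1}<r_i/10$. The sets $D_i$ are then disjoint. Let $G$ be the union of the corresponding sets $G_0$.

For large $i$, \eqref{forced} gives $\int_{D_i}h(x,Du)\dx\gtrsim\ell_i=r_i^nw_i^{1-n}$. Put $\bar s=\max\{s,1\}$. By H\"older's inequality and \eqref{omega},
\[
\int_{D_i}h(x,Du)^{\bar s}\dx\gtrsim r_i^nw_i^{-(n-1)\bar s}\ge\omega_i^{n'/p}=\frac1i.
\]
The sum over $i$ diverges.\qed

\subsection{Many fundamental solutions: proof of Theorem~\ref{thm:nonunique}}

Put $g=(n+\alpha-q)/(q-1)$. The assumption $p<\bar q<n$ means that $0<g<(n-p)/(p-1)$. In both cases $a$ is homogeneous of degree $\alpha$ and even in $x_n$. It also satisfies
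\begin{equation}\label{thin}
\int_{B_r\cap\{|x_n|<y\}}a\dx\le cr^{n+\alpha}(y/r)^j\qquad\text{for some }j>q;
\end{equation}
one can take $j=n+\alpha$ in the first case and $j=\alpha+1$ in the second. Let $\kappa=1/\int_{B_1}a\dx$. For $\theta\in[-1,1]$ and small $\rho>0$, let $u_\rho$ be the energy solution with datum
\[
f_\rho=\kappa\rho^{-n-\alpha}a(x)\,(1+\theta\operatorname{sign}x_n)\mathbf 1_{B_\rho}.
\]
These data are non-negative and approximate $\delta_0$ as $\rho\to0$.

Define a radial function $v$ by $v(1)=0$ and
\[
(-v'(r))^{q-1}=\frac{2\kappa}{n+\alpha}\,r\max\{r,\rho\}^{-n-\alpha}.
\]
Since $\dv(a(x)x)=(n+\alpha)a(x)$, we have $-\dv(a|Dv|^{q-2}Dv)=2\kappa\rho^{-n-\alpha}a\mathbf 1_{B_\rho}\ge f_\rho$. Since $\bar q>p$, the function $r^{n-1}|v'|^{p-1}$ is increasing, so $-\Delta_pv\ge0$. By comparison,
\[
0\le u_\rho\le v\le c\max\{|x|,\rho\}^{-g}.
\]
Let $X\subset B_1$ be either an annulus $B_{2r}\setminus B_r$ with $r\ge\rho$, or the ball $B_r$ with $r=\rho$. By \eqref{H1}, $\int_Xh(x,Du_\rho)\dx\le cr$. Hence $\int_{B_R}h(x,Du_\rho)\dx\le cR$ for $\rho\le R\le1/4$. Outside $B_R$, the fluxes are bounded in $L^{q'}$ by \eqref{Ht}. They are therefore equi-integrable as $\rho\to0$, and Lemma~\ref{lem:compact} gives a SOLA $u^\theta\ge0$ along a subsequence.

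It remains to show that $u^\theta$ determines $\theta$. For a small $\eps>0$, let
\[
\chi_\rho(x)=T_1\bigl(x_n\max\{|x|,\rho\}^{-1-\eps}\bigr).
\]
On $X$ we have $|D\chi_\rho|\le cr^{-1-\eps}$, and $D\chi_\rho=0$ where $|x_n|>(2r)^{1+\eps}$. By \eqref{H1} and \eqref{thin},
\[
\int_Xh(x,Du_\rho)|D\chi_\rho|\dx\le cr^{[n-p-g(p-1)]/p-\eps}+cr^{\eps(j-q)/q}\le cr^{\eps'}
\]
with $\eps'>0$. Let $\psi_R\in C_c^\infty(B_{2R})$ be a cut-off equal to $1$ on $B_R$. Test the equation for $u_\rho$ with $\psi_R\chi_\rho$, and note that $\int\chi_\rho f_\rho\dx\to\theta$. Letting $\rho\to0$, we get
\[
\Bigl|\int\chi_0\,\langle A(x,Du^\theta),D\psi_R\rangle\dx-\theta\Bigr|\le cR^{\eps'}.
\]
Thus $\theta$ is the limit of this integral as $R\to0$, and the functions $u^\theta$ are distinct.\qed

\subsection{Insulated tubes}

Assume $\cW(\beta)<0$ and let $j$ attain the minimum in \eqref{W}. For $y\in\R^{n-1}$ and small $\delta>0$, put
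\[
b_\delta(y)=(|y|^2-\delta^2)^j,\qquad \psi_\delta(y)=\min\bigl\{1,\delta^{-1-\xi}(\delta-|y|)_+\bigr\},\qquad \mathfrak m=\delta^{n-1+2j},
\]
where $\xi$ is slightly larger than $q/(j+1-q)$. The polynomial $b_\delta$ is non-negative because $j$ is even. On $\{|y|<\delta/2\}$ we have $b_\delta\approx\delta^{2j}$ and $\psi_\delta=1$. Direct computation gives
\[
\cQ:=\int b_\delta|D\psi_\delta|^q\,dy\lesssim\mathfrak m\,\delta^{\xi(j+1-q)-q},\qquad \cP:=\int|D\psi_\delta|^p\,dy\lesssim\delta^{n-1-p-\xi(p-1)}.
\]
By the choice of $j$ and $\xi$,
\begin{equation}\label{tube}
\cQ+\cP^\beta=o(\mathfrak m)\qquad\text{as }\delta\to0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}(ii)]
\emph{Step 1: a supersolution property.} Let $u$ be a SOLA with $\mu\ge0$, and let $f_l$ and $u_l$ be as in Definition~\ref{def:sola}. Then $\|(f_l)_-\|_{L^1}\to0$. Testing with $T_1((u_l)_-)$ shows that $\int_{\{-1<u_l<0\}}H(x,Du_l)\dx\to0$, so $u\ge0$. Let $\Theta_k$ be the piecewise linear function that equals $1$ on $[0,k]$ and vanishes outside $(-1,2k)$. For a compactly supported Lipschitz function $\varphi\ge0$, testing with $\Theta_k(u_l)\varphi$ gives $\int\Theta_k(u_l)\langle A(x,Du_l),D\varphi\rangle\dx\ge-o(1)$. The integrands are bounded in $L^{q'}$, so by Lemma~\ref{lem:compact}
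\begin{equation}\label{super}
\int\Theta_k(u)\langle A(x,Du),D\varphi\rangle\dx\ge0.
\end{equation}

\emph{Step 2: the construction.} Take disjoint balls $B_i$, $i\ge1$, in a compact subset of $\Omega$. In $B_i$ choose a smooth simple closed curve of length $4\ell$, where $\ell=2^i$. A neighborhood of the curve in $B_i$ has tubular coordinates $(\tau,y)\in(\R/4\ell\Z)\times B^{n-1}_\rho$. For small $\rho$, the differentials of the coordinate map and of its inverse have norm at most $2$. Define
\[
a_i=\kappa\chi(y)\bigl[b_\delta(y)+\phi(\tau)\bigr].
\]
Here $0\le\chi\in C_c^\infty(B^{n-1}_\rho)$ equals $1$ near $0$, and $\phi\ge0$ is smooth, not identically zero, and vanishes for $|\tau|\le\ell$. We fix $\kappa>0$ so small that $\|a_i\|_{C^i}\le2^{-i}$ for all $\delta\le1$.

Let $Q\subset\R^n$ be a cube centered at the point with coordinates $(0,0)$. Its side $w$ is a small fixed multiple of $\delta$, so that $Q\subset\{|y|<\delta/2\}$. Let $g_i$ be a multiple of $\mathbf 1_{\frac12Q}$ with integral $2^{-i}$. Whatever small numbers $\delta=\delta_i$ we choose, $a=\sum a_i$ is smooth and $f=\sum g_i$ has integral $1$.

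\emph{Step 3: the flux follows the tube.} Suppose that $u$ is a SOLA, so that $u\in\cS_0(2)$. Fix $i$. In this step, constants and $o(1)$ terms (as $\delta=\delta_i\to0$) may depend on $i$, but are uniform in $u$ and in the other $\delta_l$.

Some ball centered on the curve, independent of $\delta$, has $a\ge1/c$ on it. By \eqref{level}, it contains a cube of side $w$, well inside it, on which a median of $u$ is at most $c$. We join this cube to $Q$ by a chain of at most $c/\delta$ cubes of side $w$, first inside the ball and then along the curve. Throughout the chain $a\gtrsim\delta^{2j}$. By Lemma~\ref{lem:chain}, a median of $u$ on $Q$ is at most $k/2$, where $k=c\,\mathfrak m^{-1/(q-1)}$.

By \eqref{cell.low}, $|Q\cap\{u>k\}|\le c\delta^{q-1}|Q|$. Applying \eqref{cell.all} with some $t>1$ to both parts of the flux, we deduce that $\int_{Q\cap\{u>k\}}h(x,Du)\dx=o(\delta)$. Let $\varphi_0\in C_c^\infty(Q)$ be a cut-off equal to $1$ on $\frac12Q$, with $|D\varphi_0|\le c/\delta$. Then \eqref{weak} gives
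\[
\int\Theta_k(u)\langle A(x,Du),D\varphi_0\rangle\dx=2^{-i}+o(1).
\]
Let $\varphi_1=\min\{1,(2-2|\tau|/\ell)_+\}\psi_\delta(y)$. Since $\varphi_1\ge\varphi_0$, we can use \eqref{super} with $\varphi=\varphi_1-\varphi_0$. Together with \eqref{H1}, this gives
\[
2^{-i}\le\frac4\ell\int_{B_i}h(x,Du)\dx+c\bigl(k^{p-1}\cP\bigr)^{1/p}+c\bigl(k^{q-1}\cQ\bigr)^{1/q}+o(1).
\]
By \eqref{tube} with $\beta=(q-1)/(p-1)$, the last three terms tend to zero. We fix $\delta_i$ so that their sum is at most $2^{-i-1}$. Then $\int_{B_i}h(x,Du)\dx\ge1/8$ for every $i$, which contradicts the local integrability of the flux.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded} when $\cW(q/p)<0$]
Let $\Omega=(-1,1)\times B_1^{n-1}$, with coordinates $(\tau,y)$. Take disjoint balls in $B^{n-1}_{1/2}$ with centers $y_i$, and cut-offs $\chi_i$ supported in them and equal to $1$ near $y_i$. Set
\[
a=\sum_i\kappa_i\chi_i(y)b_{\delta_i}(y-y_i),\qquad g_i=K_i\psi_{\delta_i}(y-y_i),\qquad K_i=\delta_i^{-(n-1+2j)/q}.
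\]
As before, we first fix $\kappa_i>0$ so that $a$ is smooth for every choice of the $\delta_i$. By \eqref{tube} with $\beta=q/p$, the energy $e_i=\int_\Omega H(x,Dg_i)\dx$ tends to zero as $\delta_i\to0$. We choose $\delta_i$ so that $e_i\le2^{-i}\min\{1,\kappa_i\}$ and $K_i\ge i$. Then $g=\sum g_i$ has finite energy. Let $u\ge0$ be the minimizer in $g+W^{1,p}_0(\Omega)$.

Since $g_i\le g$, we have $(g_i-u)_+\in W^{1,p}_0(\Omega)$. Comparing $u$ with $\max\{u,g_i\}$ gives
\[
\int_{\{u<g_i\}}H(x,Du)\dx\le e_i.
\]
On $X_i=(-1,1)\times B_{\delta_i/2}(y_i)$ we have $g_i=K_i$. Poincar\'e's inequality in the variable $\tau$ yields
\[
\int_{X_i}(K_i-u)_+^q\dx\le\frac{c\,e_i}{\kappa_i\delta_i^{2j}}\le c\,2^{-i}K_i^q|X_i|,
\]
with $c$ independent of $i$. For large $i$, therefore, $u\ge K_i/2$ on a subset of $X_i\cap\{|\tau|<1/2\}$ of positive measure. Hence $u$ is not locally bounded.
\end{proof}

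\appendix
\section{Two facts on semialgebraic sets}

A subset of $\R^n$ has \emph{complexity} at most $D$ if it is a Boolean combination of at most $D$ sets of the form $\{P>0\}$, with polynomials $P$ of degree at most $D$. The complexity of a function is that of its graph. The sets of complexity at most $D$ are the fibers of finitely many semialgebraic families. In this appendix, constants depend only on $n$ and $D$.

We use Kurdyka's decomposition into $L$-regular cells \cite{Ku}, in the version with parameters from \cite{KP}. It states that a bounded set of complexity at most $D$ is, up to a null set, a disjoint union of at most $c$ sets, each of which has the form
\begin{equation}\label{Lcell}
\{(x',x_n):x'\in Y,\ f(x')<x_n<g(x')\}
\end{equation}
in suitable orthonormal coordinates. Here $Y$ is open, $f<g$ are $C^1$ functions with $|Df|+|Dg|\le c$, and $Y,f,g$ have complexity at most $c$.

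\begin{lemma}\label{lem:decomp}
Let $X\subset\R^n$ have complexity at most $D$ and be contained in a cube of side $w$. Let $0<\theta\le1/2$. Then $X$ contains at most $c\log^n(1/\theta)$ disjoint $w$-cells, with $c_0\le c$ and complexity at most $c$, which cover $X$ up to a set of measure at most $c\theta w^n$.
\end{lemma}

\begin{proof}
By scaling, it suffices to treat sets of diameter at most $1$, with $w=1$ in the conclusion. We use induction on $n$. For $n=1$, the set $X$ is a union of at most $c$ intervals and points. For $n>1$, we may assume that $X$ has the form \eqref{Lcell}. Put
\[
Y_l=\{x'\in Y:2^{-l-1}<g(x')-f(x')\le2^{-l}\},\qquad 0\le l\le\log_2(1/\theta).
\]
The part of $X$ that lies over none of these sets has measure at most $c\theta$. By induction, each $Y_l$ is covered by at most $c\log^{n-1}(1/\theta)$ cells, up to measure $c\theta$. The part of $X$ over the uncovered sets has measure at most $c\theta\sum_l2^{-l}$. If $\psi$ parametrizes a cell in $Y_l$, then
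\[
\phi(\xi',\xi_n)=\bigl(\psi(\xi'),\,(1-\xi_n)f(\psi(\xi'))+\xi_ng(\psi(\xi'))\bigr)
\]
parametrizes the part of $X$ over it. We have $|D\phi|\le c$ and $|\det D\phi|\approx2^{-l}|\det D\psi|$, so this part is a cell. Its complexity is at most $c$.
\end{proof}

\begin{lemma}\label{lem:marginal}
Let $C\subset\R^n$ be bounded, with complexity at most $D$. Let $Z\subset\R$ have finite measure, and let $1\le i\le n$. There is a union $Z'$ of at most $c$ intervals such that $|Z'|\le|Z|$ and
\[
|C\cap\{x_i\notin Z'\}|\le|C\cap\{x_i\notin Z\}|.
\]
\end{lemma}

\begin{proof}
Let $V(\xi)$ be the $(n-1)$-dimensional measure of $C\cap\{x_i=\xi\}$. By a theorem of Comte, Lion and Rolin \cite{CLR}, the volume of the fibers of a semialgebraic family, where finite, is a polynomial in globally subanalytic functions of the parameters and their logarithms. It is therefore definable in the o-minimal structure $\R_{\rm an,exp}$ \cite{DMM}. By uniform finiteness in o-minimal structures, for every $\lambda$ the sets $\{V>\lambda\}$ and $\{V=\lambda\}$ are unions of at most $c$ intervals, possibly degenerate.

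Let $\lambda\ge0$ be the least level with $|\{V>\lambda\}|\le|Z|$. Adding to $\{V>\lambda\}$ at most $c$ intervals contained in $\{V=\lambda\}$, we obtain a set $Z'$ with $|Z'|=|Z|$. Since $V\ge\lambda$ on $Z'$ and $V\le\lambda$ outside $Z'$, we have $\int_{Z'}V\ge\int_ZV$. This is the claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} P. Baroni, \emph{Potential theory for double phase equations with measure data}, arXiv:2611.22684.

\bibitem{BCM} P. Baroni, M. Colombo, G. Mingione, \emph{Regularity for general functionals with double phase}, Calc. Var. Partial Differential Equations \textbf{57} (2018), Paper No. 62.

\bibitem{BS} P. Bella, M. Sch\"affner, \emph{Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations}, Comm. Pure Appl. Math. \textbf{74} (2021), 453--477.

\bibitem{B6} P. B\'enilan, L. Boccardo, T. Gallou\"et, R. Gariepy, M. Pierre, J. L. V\'azquez, \emph{An $L^1$-theory of existence and uniqueness of solutions of nonlinear elliptic equations}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{22} (1995), 241--273.

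\bibitem{BG} L. Boccardo, T. Gallou\"et, \emph{Nonlinear elliptic equations with right-hand side measures}, Comm. Partial Differential Equations \textbf{17} (1992), 641--655.

\bibitem{Bo} M. Borowski, \emph{Smoothness of weight sharply discards Lavrentiev's gap for double phase functionals}, arXiv:2509.06567.

\bibitem{BCDM} M. Borowski, I. Chlebicka, F. De Filippis, B. Miasojedow, \emph{Absence and presence of Lavrentiev's phenomenon for double phase functionals upon every choice of exponents}, arXiv:2303.05877.

\bibitem{BrG} Yu. A. Brudnyi, M. I. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{37} (1973), 344--355.

\bibitem{Ch} I. Chlebicka, \emph{Measure data elliptic problems with generalized Orlicz growth}, arXiv:2008.02495.

\bibitem{CM} M. Colombo, G. Mingione, \emph{Regularity for double phase variational problems}, Arch. Ration. Mech. Anal. \textbf{215} (2015), 443--496.

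\bibitem{CLR} G. Comte, J.-M. Lion, J.-P. Rolin, \emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. \textbf{44} (2000), 884--888.

\bibitem{DKM} C. De Filippis, T. Kuusi, G. Mingione, \emph{SOLA are unique}, arXiv:2612.27173.

\bibitem{DMM} L. van den Dries, A. Macintyre, D. Marker, \emph{The elementary theory of restricted analytic fields with exponentiation}, Ann. of Math. (2) \textbf{140} (1994), 183--205.

\bibitem{ELM} L. Esposito, F. Leonetti, G. Mingione, \emph{Sharp regularity for functionals with $(p,q)$ growth}, J. Differential Equations \textbf{204} (2004), 5--55.

\bibitem{HS} J. Hirsch, M. Sch\"affner, \emph{Growth conditions and regularity, an optimal local boundedness result}, Commun. Contemp. Math. \textbf{23} (2021), 2050029.

\bibitem{Ku} K. Kurdyka, \emph{On a subanalytic stratification satisfying a Whitney property with exponent 1}, in: Real Algebraic Geometry (Rennes, 1991), Lecture Notes in Math. 1524, Springer, 1992, 316--322.

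\bibitem{KP} K. Kurdyka, A. Parusi\'nski, \emph{Quasi-convex decomposition in o-minimal structures. Application to the gradient conjecture}, Adv. Stud. Pure Math. \textbf{43} (2006), 137--177.

\bibitem{SY} K. Song, Y. Youn, \emph{Gradient estimates for degenerate elliptic measure data problems with double phase}, arXiv:2605.02470.

\bibitem{SYZ} K. Song, Y. Youn, A. Zatorska-Goldstein, \emph{Gradient estimates for singular elliptic measure data problems with double phase}, arXiv:2605.18235.

\bibitem{Zh} V. V. Zhikov, \emph{On Lavrentiev's phenomenon}, Russian J. Math. Phys. \textbf{3} (1995), 249--269.

\end{thebibliography}

\end{document}
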